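\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{para}[theorem]{}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Zalg}{\mathbb{Z}_p^{\mathrm{alg}}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\cG}{\mathcal{G}}
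\newcommand{\Ch}{\mathsf{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\title{Abhyankar's conjecture for overconvergent isocrystals.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the linear algebraic groups over $\mathbb{C}_p$ which are monodromy groups of overconvergent isocrystals on a given smooth affine curve over $\overline{\mathbb{F}}_p$, no Frobenius structure being imposed. On a hyperbolic curve, the criterion specializes to that of Raynaud and Harbater for finite groups, and to that of Ramis for groups whose number of components is prime to $p$.
\end{abstract}

\maketitle

\section{Introduction.}

M.\ Raynaud \cite{Ray} and D.\ Harbater \cite{Ha94} prove the conjecture of Abhyankar on the Galois groups of \'etale coverings of an affine curve in characteristic $p$. Let $X$ be the complement of $r\geq 1$ points in a smooth connected projective curve of genus $g$ over $\overline{\bF}_p$, and put $b=2g+r-1$. For a group $H$, let $p(H)$ be the subgroup generated by the elements of $p$-power order. Their result reads as follows.

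\begin{theorem*}[\cite{Ray}, \cite{Ha94}]
A finite group $H$ is a quotient of $\pi_1(X)$ if and only if $H/p(H)$ is generated by $b$ elements.
\end{theorem*}

J.-P.\ Ramis \cite{Ram} obtains a theorem of the same shape over $\mathbb{C}$. A linear algebraic group $G$ is the differential Galois group of an algebraic connection on a complex curve of type $(g,r)$ if and only if $G/L(G)$ is topologically generated by $b$ elements, where $L(G)$ is the subgroup generated by the tori. The resemblance between the two theorems is discussed in \cite{vdP} and \cite[\S 11.6]{vdPS}.

Overconvergent isocrystals are differential equations in characteristic $0$ which include all \'etale coverings of $X$, wild or not; see \cite{An} for the local side of this unification. Crew \cite{Cr92} attaches a monodromy group to each of them, and the common generalization of the two problems above is to decide which groups occur on $X$. Several partial results are known. Finite groups are supplied by the theorem above, and certain simple groups on $\Gm$ by the Bessel $F$-isocrystals \cite{XZ}. For $F$-isocrystals over a finite field, the radical of the geometric monodromy group is unipotent \cite{Cr92}. Matzat \cite{Ma} solves the inverse problem over fields of analytic elements, where the curve is replaced by its generic point and no overconvergence is required. An analogue for iterative differential equations is studied in \cite{MvdP}. To our knowledge, the list of monodromy groups has not been determined for any affine curve.

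\vspace{5mm}
In this article, we determine it for every $X$. For a linear algebraic group $G$, let $p(G)$ be the closed subgroup generated by the elements of $p$-power order.

\begin{theorem*}[Theorem \ref{thm:main}]
Let $G$ be a linear algebraic group over $\mathbb{C}_p$. Put $\Gamma=G/G^0$, and let $\Ch$ be the character group of $G^0$. Then $G$ is the monodromy group of an overconvergent isocrystal on $X$ with coefficients in $\mathbb{C}_p$ if and only if the following two conditions hold.
\begin{itemize}
\item[\textup{(i)}] The group $G/p(G)$ is topologically generated by $b$ elements.
\item[\textup{(ii)}] If $X\cong\bA^1$, then $\Ch^{p(\Gamma)}=0$. If $X\cong\Gm$, then $\Ch^{p(\Gamma)}=\Ch^{\Gamma}$.
\end{itemize}
\end{theorem*}

On a hyperbolic curve, condition (ii) is empty, so that Abhyankar's criterion holds unchanged for all linear algebraic groups. The theorem has the following consequences.

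\begin{corollary*}[Corollary \ref{cor:main}]
\textup{(i)} If $b\geq 2$ and the order of $G/G^0$ is prime to $p$, then $G$ occurs on $X$ if and only if it satisfies the criterion of Ramis.

\textup{(ii)} A connected group occurs on $\bA^1$ if and only if it is perfect.

\textup{(iii)} Every linear algebraic group occurs on some open subset of $\bA^1$.
\end{corollary*}

The theorem of Raynaud and Harbater is an input of our proof. As is customary in differential Galois theory (\cite{MS}, \cite[Chapter 11]{vdPS}), we treat separately the semisimple part, the central torus and the unipotent radical. For the semisimple part, we construct Zariski dense $p$-adic representations of $\pi_1(X)$ with finite inertia; the necessary cohomology classes are produced by prescribing Euler factors of an $L$-function modulo $p$. For the torus, we multiply suitable differential forms by irrational algebraic elements of $\bZ_p$. Such numbers are not $p$-adic Liouville numbers. Therefore the index formula remains available without a Frobenius structure, and it takes care of the unipotent radical.

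\vspace{5mm}
The article consists of three sections.

Section 1 collects what we need on the Tannakian group of overconvergent isocrystals, its relation with $\pi_1(X)$, and the index formula.

Section 2 contains the construction of isocrystals with reductive monodromy.

In Section 3, we add the unipotent radical, prove the main theorem, and deduce the corollary.

\subsection*{Conventions and Notations.}

We put $K=\mathbb{C}_p$, with ring of integers $O_K$, maximal ideal $\fm$ and residue field $k=\overline{\bF}_p$. The letter $E$ stands for a finite extension of $\bQ_p$ inside $K$. The ring of the elements of $\bZ_p$ which are algebraic over $\bQ$ is denoted by $\Zalg$. It has infinite rank over $\bZ$.

A \emph{curve} is a smooth connected affine curve over $k$. We fix a curve $X$ and keep the notation $g$, $r$, $b$. We write $\overline{X}$ for its smooth compactification and $\partial X=\overline{X}\setminus X$. For $x\in\partial X$, let $I_x$ be the absolute Galois group of the completion of $k(X)$ at $x$. The symbol $\Sw$ denotes the sum of the Swan conductors over $\partial X$. Base points are omitted from the notation.

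Representations are finite-dimensional. An algebraic group is \emph{topologically generated by $n$ elements} if it has a Zariski dense subgroup with $n$ generators. The character and cocharacter groups are denoted by $\Ch^{*}$ and $\Ch_{*}$.

\section{Overconvergent isocrystals on a curve.}

\subsection{The Tannakian group.}

This subsection fixes the notation on overconvergent isocrystals \cite{LS}, \cite{Cr92}, and describes the finite quotients of their Tannakian group.

\begin{para}\label{para:isoc}
Let $A_X^{\dag}$ be the dagger algebra over $K$ of a smooth lift of $X$, and let $A_X$ be its completion. The supremum norm of $A_X$ is multiplicative, and the reduction of $A_X$ is $k[X]$. An overconvergent isocrystal $\sE$ on $X$ is a finite projective $A_X^{\dag}$-module with an overconvergent connection $\nabla$. By the continuity of the radius of convergence (\cite{CD}, \cite{Ba}), a connection is overconvergent if and only if it has a basis of horizontal sections on the generic open unit disc. In particular, overconvergence is stable under extensions. An overconvergent connection is trivial on the residue disc of every point of $X$.

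These objects form a Tannakian category over $K$, neutralized by the fiber at a point of $\Sp A_X$. Let $\Pi(X)$ be its group. The monodromy group of $\sE$ is the image of $\Pi(X)$ in the general linear group of the fiber. Thus the monodromy groups on $X$ are exactly the algebraic quotients of $\Pi(X)$.

We denote the kernel and the cokernel of $\nabla$ by $H^0(X,\sE)$ and $H^1(X,\sE)$. If $V$ is the representation corresponding to $\sE$, then $H^i(\Pi(X),V)=H^i(X,\sE)$ for $i=0,1$; for $i=1$, both sides classify extensions of the unit object by $\sE$. Hence $H^1(\Pi(X),-)$ preserves surjections.
\end{para}

\begin{para}\label{para:cover}
Let $Y\to X$ be a connected \'etale Galois covering with group $H$. It lifts to a Galois extension $A_Y^{\dag}/A_X^{\dag}$, and the overconvergent isocrystals on $X$ are the $H$-equivariant ones on $Y$. This gives an exact sequence
\[
1\longrightarrow\Pi(Y)\longrightarrow\Pi(X)\longrightarrow H\longrightarrow 1.
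\]
We need the following converse. For proper varieties, compare \cite{LZ}.
\end{para}

\begin{lemma}\label{lem:finite}
Every surjection from $\Pi(X)$ onto a finite group $H$ arises from an \'etale Galois covering of $X$.
\end{lemma}

\begin{proof}
The algebra of functions on $H$ corresponds to an $H$-torsor $B^{\dag}$ over $A_X^{\dag}$ whose natural connection is overconvergent. Put $B=B^{\dag}\otimes A_X$, and let $Y$ be the canonical reduction of $\Sp B$. It is reduced, purely one-dimensional and finite over $X$, hence flat over $X$. Its degree is at most $|H|$, because elements linearly independent over $k[X]$ lift to elements linearly independent over $A_X$.

The connection of $B$ is trivial on the residue disc of any $x\in X(k)$. The inverse image of this disc is therefore a disjoint union of $|H|$ discs, permuted simply transitively by $H$. Since the formal fibers of $\Sp B\to Y$ are connected \cite{Bo}, these discs correspond bijectively to the points of $Y$ above $x$. It follows that $Y\to X$ is an \'etale $H$-torsor.

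By Hensel's lemma, the lift of $Y$ maps equivariantly to $B$, and this map of torsors is an isomorphism. The isomorphism overconverges, since it is given by an idempotent of the tensor product of the two algebras, and a dagger algebra has the same idempotents as its completion. Finally, $Y$ is connected because $H^0(X,B^{\dag})=K$.
\end{proof}

\subsection{$p$-adic representations.}

Here we pass from representations of $\pi_1(X)$ to quotients of $\Pi(X)$.

\begin{definition}
A continuous homomorphism on $\pi_1(X)$ is \emph{finitely ramified} if $I_x$ has finite image for every $x\in\partial X$.
\end{definition}

\begin{para}\label{para:unitroot}
By Crew \cite{Cr87} and Tsuzuki \cite{Ts1}, finitely ramified $E$-representations of $\pi_1(X)$ are equivalent to overconvergent unit-root $F$-isocrystals. Forgetting Frobenius and extending scalars to $K$, we get an exact tensor functor $V\mapsto\sE(V)$. It has the following descriptions.

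Let $A_{\infty}$ be the completion, for the supremum norm, of the union of the $A_{X'}$, where $X'$ runs over the finite subcoverings of a universal covering of $X$. Then
\[
\sE(V)\otimes A_{\infty}=V\otimes_E A_{\infty},
\]
compatibly with the action of $\pi_1(X)$, and the elements of $V$ are horizontal. A $K$-point of $A_\infty$ above the base point identifies the fiber of $\sE(V)$ with $V_K=V\otimes_EK$. Consequently, for an algebraic group $G$ over $E$, a finitely ramified $\rho\colon\pi_1(X)\to G(E)$ induces a homomorphism $\rho^{\dag}\colon\Pi(X)\to G_K$.

For $x\in\partial X$, let $\sR_x$ be the Robba ring at $x$, with a coordinate $t$. If $W$ is a $K$-representation of $I_x$ with finite image, and if $\sR'/\sR_x$ is the extension attached to a finite quotient through which $I_x$ acts, we put $\sE_x(W)=(W\otimes_K\sR')^{I_x}$. Then $\sE(V)\otimes\sR_x=\sE_x(V_K)$.
\end{para}

The next lemma is a version over $K$ of Crew's computation of the monodromy of unit-root $F$-isocrystals \cite{Cr92}.

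\begin{lemma}\label{lem:dense}
If $\rho$ has Zariski dense image, then $\rho^{\dag}$ is surjective.
\end{lemma}

\begin{proof}
Taylor expansion at the chosen point is isometric on each $A_{X'}$, because it is injective on $k[X']$. Hence $A_{\infty}$ embeds into a power series ring over $K$, and its fraction field $F$ is a differential field with field of constants $K$.

Let $V$ be a representation of $G$ over $E$, and let $\sL$ be a subobject of $\sE(V)$. Being a differential submodule of the trivial module $V\otimes_EF$, the module $\sL\otimes F$ equals $L\otimes_KF$ for a subspace $L\subset V_K$. This subspace is stable under $\pi_1(X)$, hence under $G_K$. The direct summands $\sL\otimes A_{\infty}$ and $L\otimes_K A_{\infty}$ of $V\otimes_E A_\infty$ agree over $F$, so they are equal, and the fiber of $\sL$ is $L$. We have shown that every $\Pi(X)$-stable subspace of $V_K$ is $G_K$-stable. By Chevalley's theorem, the image of $\rho^{\dag}$ is the stabilizer of a line in some $V_K$, and so it is $G_K$.
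\end{proof}

\subsection{The index formula.}

\begin{para}\label{para:kummer}
For $a\in\bZ_p$, let $\sK_a=(\sR_x,\,d+a\,dt/t)$ be the Kummer module. Every unit of $\sR_x$ has the form $s=ct^m(1+h)$, with $c\in K^{\times}$, $m\in\bZ$ and $|h|<1$ on an annulus near the boundary. The binomial series $(1+h)^a$ converges there, so that
\begin{equation}\label{eq:binomial}
a\dlog s=am\,dt/t+\dlog (1+h)^a .
\end{equation}
In particular, $(\sR_x,d+a\dlog s)\cong\sK_{am}$.

The following theorem is a special case of the $p$-adic Euler--Poincar\'e formula of Christol and Mebkhout \cite{CM3}, \cite{CM4}; for an arbitrary complete ground field such as $K$, see Poineau and Pulita \cite{PP}. The non-Liouvilleness hypotheses of that formula hold because all the exponents and their differences are algebraic. The irregularity of $\sE_x(W)\otimes\sK_a$ is that of $\sE_x(W)$, which is the Swan conductor $\Sw_x(W)$ by \cite{Ts2}.
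\end{para}

\begin{theorem}\label{thm:index}
Let $\sE$ be an overconvergent isocrystal on $X$. Assume that, for each $x\in\partial X$, we have $\sE\otimes\sR_x\cong\bigoplus_i\sE_x(W_{x,i})\otimes\sK_{a_{x,i}}$, where the $W_{x,i}$ have finite image and $a_{x,i}\in\Zalg$. Then
\[
\dim H^1(X,\sE)-\dim H^0(X,\sE)=(b-1)\operatorname{rank}\sE+\sum_{x,i}\Sw_x(W_{x,i}).
\]
\end{theorem}

\section{Isocrystals with reductive monodromy.}

\subsection{Two lemmas on $\pi_1(X)$.}

The first lemma provides coverings with large conductors. Its proof uses the relation between cohomology and split embedding problems, as in \cite{Se}.

\begin{lemma}\label{lem:swan}
Let $H$ be a finite group such that $H/p(H)$ is generated by $b$ elements, and let $N$ be an integer. Then there is a surjection $f\colon\pi_1(X)\to H$ such that $\Sw(\tau\circ f)\geq N$ for every $K$-representation $\tau$ of $H$ on which $p(H)$ acts non-trivially.
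\end{lemma}

\begin{proof}
It suffices to consider irreducible $\tau$, for which $\tau^{p(H)}=0$. Take a prime $\ell\equiv 1\pmod{p|H|}$. Each such $\tau$ corresponds to an absolutely irreducible $\bF_{\ell}$-representation $\overline{\tau}$ whose invariants under every subgroup have the same dimension as those of $\tau$. Let $M$ be the direct sum of $n$ copies of each $\overline{\tau}$. We have $M=[p(H),M]\subset p(M\rtimes H)$. By the theorem of Raynaud and Harbater, there is a surjection $\pi_1(X)\to M\rtimes H$. Let $f$ be its second component.

The first component gives $n$ classes in each $H^1(X,\overline{\tau})$. They are linearly independent, since otherwise the induced map to some quotient $\overline{\tau}\rtimes H$ would not be surjective. The Grothendieck--Ogg--Shafarevich formula now gives $n\leq(b-1)\dim\tau+\Sw(\tau\circ f)$, and we take $n$ large.
\end{proof}

\begin{para}\label{para:modp}
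Let $M$ be a finite $\bF_p[\pi_1(X)]$-module. Both $X$ and $\overline{X}$ have \'etale $p$-cohomological dimension at most one. Hence $H^2(\pi_1(X),M)=0$ and $H^2_c(X,M)=0$, and we have an exact sequence
\begin{equation}\label{eq:modp}
\bigoplus_{x\in\partial X}M^{I_x}\to H^1_c(X,M)\to H^1(\pi_1(X),M)\to\bigoplus_{x\in\partial X}H^1(I_x,M)\to 0.
\end{equation}
The second lemma is the profinite form of a known local-global principle; compare \cite{Ka} and \cite{Ha00}.
\end{para}

\begin{lemma}\label{lem:lift}
Let $Q$ be a second countable profinite group, let $P$ be a closed normal pro-$p$ subgroup, and let $\overline{\rho}\colon\pi_1(X)\to Q/P$ be a continuous homomorphism. For each $x\in\partial X$, let $\sigma_x\colon I_x\to Q$ be a continuous lift of $\overline{\rho}|_{I_x}$. Then $\overline{\rho}$ has a continuous lift $\rho\colon\pi_1(X)\to Q$ such that each $\rho|_{I_x}$ is $P$-conjugate to $\sigma_x$.
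\end{lemma}

\begin{proof}
Choose a basis $P=P_0\supset P_1\supset\cdots$ of open subgroups of $P$, normal in $Q$, with $M_i=P_i/P_{i+1}$ elementary abelian. Suppose that we have a lift $\rho_i$ to $Q/P_i$ which agrees on each $I_x$ with a $P$-conjugate $\sigma_{x,i}$ of $\sigma_x$. Since $H^2(\pi_1(X),M_i)=0$, it lifts to $Q/P_{i+1}$. The difference between this lift and $\sigma_{x,i}$ is a class in $H^1(I_x,M_i)$. By \eqref{eq:modp}, we can make all these classes vanish by modifying the lift with a global cocycle. The resulting $\rho_{i+1}$ agrees on $I_x$ with a $P_i$-conjugate $\sigma_{x,i+1}$ of $\sigma_{x,i}$. The products of the conjugating elements converge, and $\rho=\varprojlim\rho_i$ has the required property.
\end{proof}

\subsection{A lemma on pull-backs.}

The cohomology of an $\bF_p$-sheaf is not governed by an Euler characteristic formula. The following lemma, on which the rest of this section depends, makes it large by a different method.

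\begin{lemma}\label{lem:pullback}
Let $\rho_0\colon\pi_1(\bA^1)\to\cG$ be a continuous surjection onto a compact $p$-adic Lie group, and let $f\colon\pi_1(X)\to H$ be a surjection onto a finite group. Let $W_1,\dots,W_s$ be finite simple continuous $\bF_p[\cG\times H]$-modules on each of which $\cG$ acts non-trivially. Fix $x_{\infty}\in\partial X$ and an integer $N$.

Then there is a morphism $\varphi\colon X\to\bA^1$ with the following properties.
\begin{itemize}
\item[\textup{(i)}] The homomorphism $\rho_{\varphi}=(\rho_0\circ\varphi_{*},f)\colon\pi_1(X)\to\cG\times H$ is surjective.
\item[\textup{(ii)}] For the action through $\rho_\varphi$, we have $\dim_{\bF_p}H^1_c(X,W_j)\geq N$ for all $j$.
\item[\textup{(iii)}] At $x_{\infty}$, the function $\varphi$ has a pole of order prime to $p$ and at least $N$.
\end{itemize}
\end{lemma}

\begin{proof}
Take an open normal pro-$p$ subgroup of $\cG$ acting trivially on the $W_j$, and let $\Lambda$ be the quotient of $\cG$ by the Frattini subgroup of this subgroup. Then $\Lambda$ is finite, and the kernel of $\cG\times H\to\Lambda\times H$ lies in the Frattini subgroup of $\cG\times H$. For (i), it therefore suffices to obtain surjectivity onto $\Lambda\times H$.

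\emph{The trace on $W_j$ depends on the first variable.} That is, there are $g_j\in\Lambda$ and $h_j\in H$ with
\begin{equation}\label{eq:trace}
\operatorname{tr}\big((g_j,h_j)\mid W_j\big)\neq\operatorname{tr}\big((1,h_j)\mid W_j\big).
\end{equation}
Indeed, $W_j\otimes\overline{\bF}_p$ is a sum of pairwise non-isomorphic simple modules, none of which has non-zero $\Lambda$-invariants. On the other hand, $(g,h)\mapsto\operatorname{tr}((1,h)\mid W_j)$ is a sum of trace functions of simple modules with trivial $\Lambda$-action. The claim follows from the linear independence of the trace functions of simple modules.

\emph{The choice of $\varphi$.} Choose a finite field $\bF_q$ over which $X$, the point $x_{\infty}$, the $\Lambda$-covering of $\bA^1$ and the $H$-covering of $X$ are defined, together with the group actions. Let $X_0$ be the model of $X$. Both coverings are geometrically connected. By the Chebotarev density theorem, for all large $d$, every conjugacy class of $\Lambda$ is the Frobenius class of a point of $\bA^1(\bF_{q^d})$, and every conjugacy class of $H$ is the Frobenius class of at least $|\Lambda|$ closed points of $X_0$ of degree $d$. Fix such integers $d_0<d_1<\dots<d_s$ with $d_0\geq N$.

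If $\varphi\in\sO(X_0)$ and if $x$ is a closed point of $X_0$, the Frobenius class $\mathrm{Fr}_x$ in $\Lambda\times H$ depends only on $x$ and on the value $\varphi(x)$ in the residue field. Consider
\[
L_j(z)=\prod_{x}\det\big(1-z^{\deg x}\,\mathrm{Fr}_x\mid W_j\big)^{-1}\in\bF_p[[z]].
\]
The coefficient of $z^d$ is the sum of $\sum_{\deg x=d}\operatorname{tr}(\mathrm{Fr}_x\mid W_j)$ and a term which depends only on the points of smaller degree.

We prescribe the values $\varphi(x)$ at all closed points of degree at most $d_s$, in the order of increasing degree. In degree $d_0$, we arrange that every conjugacy class of $\Lambda\times H$ appears. In degree $d_j$ with $j\geq 1$, we arrange that the coefficient of $z^{d_j}$ in $L_j$ is non-zero. This is possible by \eqref{eq:trace}: changing the value at a single point whose Frobenius class in $H$ is that of $h_j$ changes this coefficient. The other values are arbitrary. By the Riemann--Roch theorem, for every large $m$ there is a function $\varphi\in\sO(X_0)$ with these values and with a pole of order exactly $m$ at $x_{\infty}$. We choose $m$ so that (iii) holds.

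\emph{Verification of \textup{(i)} and \textup{(ii)}.} The image of $\pi_1(X_0)$ meets every conjugacy class of $\Lambda\times H$, so it is the whole group. The image of $\pi_1(X)$ is then a normal subgroup, and all Frobenius elements of degree $d_0$ lie in a single coset of it. These elements exhaust the group, which proves (i).

We have $H^0_c(X,W_j)=H^2_c(X,W_j)=0$. Hence Deligne's congruence formula \cite[Th\'eor\`eme 2.2]{De} reads
\[
L_j(z)=\det\big(1-z\,\mathrm{Fr}_q\mid H^1_c(X,W_j)\big).
\]
As the coefficient of $z^{d_j}$ is non-zero, we get $\dim H^1_c(X,W_j)\geq d_j\geq N$.
\end{proof}

\subsection{Semisimple groups.}

We now enlarge the image of $\rho_\varphi$ to a Zariski dense subgroup of a semisimple group, while keeping its inertia unchanged.

\begin{lemma}\label{lem:enlarge}
Let $S$ be a connected semisimple group over $E$ with an action of a finite group $H$, and let $\iota\colon\SL_2\to S$ be a homomorphism over $E$ whose image is fixed pointwise by $H$. Let $\rho_0\colon\pi_1(\bA^1)\to\SL_2(E)$ be finitely ramified with image $\cG$, which acts on $\fs=\operatorname{Lie}S$ through $\iota$. Assume that
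\begin{equation}\label{eq:span}
\fs=\sum_{g}(g-1)\fs,
\end{equation}
where $g$ runs over the elements of $\cG$ of finite order prime to $p$. Let $f$, $x_{\infty}$ and $N$ be as in Lemma \ref{lem:pullback}.

Then there are a morphism $\varphi$ satisfying Lemma \ref{lem:pullback} \textup{(iii)} and a continuous lift $\rho\colon\pi_1(X)\to S(E)\rtimes H$ of $f$ such that the image of $\rho$ is Zariski dense and contains $\iota(\cG)$, and such that each $\rho|_{I_x}$ is conjugate to $(\iota\circ\rho_0\circ\varphi_*,f)|_{I_x}$. In particular, $\rho$ is finitely ramified.
\end{lemma}

\begin{proof}
Put $C=\cG\times H$. Let $L_0\subset\fs$ be a $C$-stable $\bZ_p$-lattice, and put $L=\sum_g(g-1)L_0$ with $g$ as in \eqref{eq:span}. It is again a $C$-stable lattice. Since $g$ has order prime to $p$, we have $(g-1)L_0=(g-1)^2L_0$, so that $L=\sum_g(g-1)L$. Therefore $\cG$ acts non-trivially on every simple quotient of the $C$-module $L/pL$. Let $M=\bigoplus_jW_j^{n_j}$ be the largest semisimple quotient of $L/pL$, the $W_j$ being simple and pairwise non-isomorphic.

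After multiplying $L$ by a power of $p$, we may assume that $P=\exp L$ is a uniform open subgroup of $S(E)$ \cite[Chapter 9]{DDMS}. It is stable under $C$, and its Frattini quotient is the $C$-module $L/pL$.

Apply Lemma \ref{lem:pullback} to the $W_j$, with $N$ increased if necessary. The groups $H^1(C,W_j)$ are finite and independent of $\varphi$, and the first term of \eqref{eq:modp} has dimension at most $r\dim W_j$. Hence we may assume that $H^1(\pi_1(X),W_j)$ contains $n_j$ classes which vanish on every $I_x$ and are linearly independent over $\operatorname{End}_C(W_j)$ modulo $H^1(C,W_j)$. They define a cocycle $c\colon\pi_1(X)\to M$ and a homomorphism
\[
\overline{\rho}=(c,\rho_{\varphi})\colon\pi_1(X)\longrightarrow M\rtimes C.
\]
This homomorphism is surjective. Otherwise, the submodule $c(\ker\rho_{\varphi})$ would be killed by a non-zero $C$-linear map $M\to W_j$, and a non-trivial combination of our classes would be inflated from $C$.

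As $c$ is a coboundary on $I_x$, the restriction $\overline{\rho}|_{I_x}$ is $M$-conjugate to $\rho_{\varphi}|_{I_x}$. It thus lifts to a $P$-conjugate of $\rho_{\varphi}|_{I_x}$ in $P\rtimes C$. Lemma \ref{lem:lift} gives a lift $\widetilde{\rho}\colon\pi_1(X)\to P\rtimes C$ of $\overline{\rho}$ whose restriction to each $I_x$ is $P$-conjugate to that of $\rho_{\varphi}$. The image of $\widetilde{\rho}(\ker\rho_{\varphi})$ in $L/pL$ is a $C$-submodule which maps onto $M$, so it is all of $L/pL$. Hence $\widetilde{\rho}(\ker\rho_{\varphi})=P$, and $\widetilde{\rho}$ is surjective.

Let $\rho$ be the composite of $\widetilde\rho$ with the homomorphism $P\rtimes C\to S(E)\rtimes H$ sending $(u,g,h)$ to $(u\iota(g),h)$. Since $P$ is Zariski dense in $S$, this $\rho$ has the required properties.
\end{proof}

\begin{lemma}\label{lem:seed}
For a suitable $E$, there is a finitely ramified $\rho_0\colon\pi_1(\bA^1)\to\SL_2(E)$ whose image is Zariski dense and contains a non-central element of finite order prime to $p$.
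\end{lemma}

\begin{proof}
Assume first that $p\leq 5$. The binary icosahedral group $\cG\subset\SL_2(E)$ satisfies $\cG=p(\cG)$, so it is a quotient of $\pi_1(\bA^1)$. It acts irreducibly on $\mathfrak{sl}_2$ and has a non-central element of order prime to $p$, whence \eqref{eq:span}. We conclude by Lemma \ref{lem:enlarge} with $X=\bA^1$, $S=\SL_2$ and $H=1$.

Assume next that $p\geq 7$, and take a surjection $\pi_1(\bA^1)\to\SL_2(\bF_p)$. After a pull-back by $t\mapsto t^m$ with $m$ prime to $p$, the inertia group is a $p$-group. Surjectivity is preserved because $\SL_2(\bF_p)$ is perfect. We may then assume that the inertia group is generated by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. This matrix lifts to the element $\left(\begin{smallmatrix}\zeta&1\\0&\zeta^{-1}\end{smallmatrix}\right)$ of order $p$ in $\SL_2(\bZ_p[\zeta])$, where $\zeta$ is a primitive $p$-th root of unity. Lemma \ref{lem:lift} gives a finitely ramified lift $\rho_0$ to $\SL_2(\bZ_p[\zeta])$.

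The image of $\rho_0$ is an extension of $\SL_2(\bF_p)$ by a pro-$p$ group, so it has an element of order $4$. It is Zariski dense because a proper algebraic subgroup of $\SL_2$ is either solvable or of order $120$.
\end{proof}

\begin{proposition}\label{prop:semisimple}
Let $S$ be a split semisimple group over $\bQ$ on which a finite group $H$ acts preserving a pinning. Let $f\colon\pi_1(X)\to H$ be a surjection, and let $N$ be an integer. Then, for a suitable $E$, there is a finitely ramified lift $\rho\colon\pi_1(X)\to S(E)\rtimes H$ of $f$ with Zariski dense image, such that $\Sw(V\circ\rho)\geq N$ for every representation $V$ of $S_K\rtimes H$ on which $S_K$ acts non-trivially.
\end{proposition}

\begin{proof}
Let $\iota\colon\SL_2\to S$ be the principal homomorphism attached to the pinning. Its image is fixed pointwise by $H$ and lies in no proper closed normal subgroup of $S$, and $\fs$ has no non-zero $\SL_2$-invariants \cite{Ko}. Take $\rho_0$ from Lemma \ref{lem:seed}. The right-hand side of \eqref{eq:span} is stable under the image of $\rho_0$, hence under $\SL_2$. A non-central element acts trivially on the quotient of $\fs$ by this subspace. So $\SL_2$ acts trivially on the quotient, which is therefore zero. Thus Lemma \ref{lem:enlarge} applies and yields $\rho$, the order $m$ of the pole of $\varphi$ at $x_{\infty}$ being as large as we wish.

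Let $I$ be the inertia group of $\bA^1$ at infinity. Since $\bA^1$ has no non-trivial tame covering, there is $u>0$ such that the ramification group $I^u$, in the upper numbering, satisfies $\rho_0(I^u)\not\subset\{\pm1\}$. As $m$ is prime to $p$, the map $\varphi_*$ identifies $I_{x_{\infty}}^{mu}$ with $I^u$. For $m$ large, $f$ is trivial on $I_{x_{\infty}}^{mu}$. If $S_K$ acts non-trivially on $V$, then the kernel of the action of $\SL_2$ on $V$ lies in $\{\pm1\}$. Hence $I_{x_{\infty}}^{mu}$ acts non-trivially on $V$, and $\Sw(V\circ\rho)\geq mu$.
\end{proof}

\subsection{Tori.}

Representations of $\pi_1(X)$ do not suffice for tori, since the Jacobians involved may have $p$-rank zero. We work directly with differential forms instead.

\begin{definition}
Let $Y$ be a curve. We denote by $\Sigma$ the group of the differential forms $\omega$ over $A_Y^{\dag}$ with the following properties.
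\begin{itemize}
\item[(a)] The connection $d+\omega$ on $A_Y^{\dag}$ is overconvergent.
\item[(b)] For each $y\in\partial Y$, we have $\omega=a\,dt/t+\dlog h$ with $a\in\Zalg$ and $h\in\sR_y^{\times}$.
\end{itemize}
By \eqref{eq:binomial}, condition (b) does not depend on the coordinate $t$. Let $\Sigma_0\subset\Sigma$ be the group of the forms $\dlog u$ for the units $u$ of $A_Y^{\dag}$. We write $H^1(Y)$ for the first cohomology of the unit object.
\end{definition}

The last part of the next proof uses the map from the universal cover of a $p$-divisible group to its universal vector extension, as in \cite{Co} and \cite[\S 3.2]{SW}.

\begin{lemma}\label{lem:forms}
\textup{(i)} The group $\Sigma$ is a $\Zalg$-module.

\textup{(ii)} The image of $\Sigma_0$ in $H^1(Y)$ is a finitely generated abelian group.

\textup{(iii)} The image of $\Sigma$ spans $H^1(Y)$ over $K$.
\end{lemma}

\begin{proof}
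(i) Let $\omega\in\Sigma$ and $a\in\Zalg$. The form $a\omega$ satisfies (b) by \eqref{eq:binomial}. The horizontal section $v$ of $d+\omega$ on the generic open unit disc, normalized to be $1$ at the center, has no zeros. So $|v-1|<1$ on this disc, and $v^a$ is a horizontal section of $d+a\omega$ there. This gives (a).

(ii) Up to a constant factor, a unit $u$ has norm one and reduces to a unit of $k[Y]$. The group $k[Y]^{\times}/k^{\times}$ is finitely generated. If the reduction of $u$ is $1$, then $\log u\in A_Y^{\dag}$ and $\dlog u$ is exact.

(iii) Let $\sY$ be a smooth projective lift of $\overline{Y}$ over $W(k)$. We regard $A_Y^{\dag}$ as the ring of overconvergent functions on the tube of $Y$ in $\sY_K$. The residues give an exact sequence
\[
0\to H^1_{\mathrm{dR}}(\sY_K)\to H^1(Y)\to K^{\partial Y}\xrightarrow{\ \mathrm{sum}\ }K.
\]
Every divisor class of degree zero over $k=\overline{\bF}_p$ is torsion, and every unit of $k[Y]$ lifts to a unit of $A_Y^{\dag}$. Hence the residues of the elements of $\Sigma_0$ span the kernel of the sum. It remains to show that the span of $\Sigma$ contains $H^1_{\mathrm{dR}}(\sY_K)$.

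Let $J$ be the Jacobian of $\sY$, and let $J^{\natural}$ be the group of isomorphism classes of line bundles with connection on $\sY_{O_K}$. We have an exact sequence
\[
0\to H^0(\sY_{O_K},\Omega^1)\to J^{\natural}\to J(O_K)\to 0.
\]
Put $D=\bigcap_np^nJ^{\natural}$.

\emph{Every element of $D$ is solvable in the generic open unit disc.} Indeed, near the generic point of $\overline Y$, an element of $p^nJ^{\natural}$ has a connection form $p^n w\,dt$, where $t$ is an \'etale coordinate and $w$ is integral. In the coordinate $z$ on the generic disc, its horizontal section is $\exp(-p^n\sum_{i\geq1}w_iz^i/i)$ with $|w_i|\leq1$. For any $\lambda<1$, the numbers $\lambda^i/|i|$ are bounded, so this series converges for $|z|\leq\lambda$ once $n$ is large. This proves the claim. By Dwork's transfer theorem, an element of $D$ is also trivial on every residue disc of $\overline{Y}$. Consequently, if $(M,\nabla)\in D$ and if $e$ generates $M$ over $A_Y^{\dag}$, then $\nabla e/e$ belongs to $\Sigma$.

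\emph{The group $D$ maps onto $J(O_K)$.} Let $(\xi_n)_{n\geq0}$ be a sequence in $J(O_K)$ with $p\xi_{n+1}=\xi_n$. Choose lifts $\widetilde{\xi}_n\in J^{\natural}$, and put $\eta_n=p\widetilde{\xi}_{n+1}-\widetilde{\xi}_n\in H^0(\sY_{O_K},\Omega^1)$. The lifts
\[
\xi_n^{\natural}=\widetilde{\xi}_n+\sum_{i\geq0}p^i\eta_{n+i}
\]
satisfy $p\xi_{n+1}^{\natural}=\xi_n^{\natural}$, so that $\xi_0^{\natural}\in D$. As $K$ is algebraically closed, $J(O_K)=J(K)$ is divisible, and $\xi_0$ may be any element.

If $\xi_0=0$, then $\xi_0^{\natural}=\lim p^n\widetilde{\xi}_n$ is a holomorphic form. The resulting map from the Tate module $T_pJ$ to $H^0(\sY_K,\Omega^1)$ is, up to sign, the Hodge--Tate map (\cite[Chapter I]{MM}, \cite{Co}). Its image spans $H^0(\sY_K,\Omega^1)$ over $K$ by Tate \cite[\S 4]{Ta}. Hence the span of $\Sigma$ contains $H^0(\sY_K,\Omega^1)$.

\emph{Finally, we treat the quotient $H^1(\sY_K,\sO)$.} Let $Y'\subset\overline{Y}$ be an affine open subset containing $\partial Y$. The space $H^1(\sY_K,\sO)$ is spanned by the \v{C}ech classes of the functions $\psi$ on the formal lift of $Y\cap Y'$ over $W(k)$. Let $M$ be the line bundle on $\sY$ with transition function $\exp(p^2\psi)$, and choose $\nabla$ with $(M,\nabla)\in D$.

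The reduction of $M$ is trivial. Lift its trivialization to algebraic sections $e$ and $e'$ over affine open subsets of $\sY$ with special fibers $Y$ and $Y'$. They generate $M$ on strict neighborhoods of the respective tubes, and $u=e/e'$ satisfies $|u-1|<1$ on a strict neighborhood of the tube of $Y\cap Y'$. The triple $(\nabla e/e,\nabla e'/e',\log u)$ is then a \v{C}ech--de Rham cocycle on $\sY_K$. Its class restricts to the class of $\nabla e/e\in\Sigma$ in $H^1(Y)$. Its image in $H^1(\sY_K,\sO)$ is the class of $p^2\psi$, because $e$ and $e'$ differ from the formal generators by units congruent to $1$ modulo $\fm$. This completes the proof.
\end{proof}

\begin{proposition}\label{prop:torus}
Let $S$ be a connected semisimple group over $E$ and $T$ a torus over $K$, both with an action of a finite group $H$. Let $\rho\colon\pi_1(X)\to S(E)\rtimes H$ be finitely ramified with Zariski dense image. Assume that $H^1(\Pi(X),\tau)\neq0$ for every irreducible constituent $\tau$ of the $H$-module $\Ch^*(T)\otimes K$.

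Then there is a surjection $\Pi(X)\to(T\times S_K)\rtimes H$ such that every representation $V$ of this group satisfies
\begin{equation}\label{eq:euler}
\dim H^1(\Pi(X),V)=(b-1)\dim V+\dim V^{\Pi(X)}+\Sw(V\circ\rho).
\end{equation}
\end{proposition}

\begin{proof}
Let $Y\to X$ be the $H$-covering defined by $\rho$. The group $H$ acts on $\Sigma$ and $\Sigma_0$. Let $\varepsilon\in\bQ[H]$ be the central idempotent of an irreducible constituent of $\Ch^*(T)\otimes\bQ$. Since $H^1(\Pi(X),\tau)=(H^1(Y)\otimes\tau)^H$ and rational representations of $H$ are self-dual, the assumption gives $\varepsilon H^1(Y)\neq0$. By Lemma \ref{lem:forms} (iii), some $\omega\in\Sigma$ has $\varepsilon[\omega]\neq0$. The classes $\varepsilon[a\omega]$, for $a\in\Zalg$, span a $\bQ$-vector space of infinite dimension. By Lemma \ref{lem:forms} (i) and (ii), the space $\varepsilon\big((\Sigma/\Sigma_0)\otimes\bQ\big)$ is therefore infinite-dimensional.

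It follows that $\Ch^*(T)\otimes\bQ$ embeds equivariantly into $(\Sigma/\Sigma_0)\otimes\bQ$. Lifting this embedding to $\Sigma\otimes\bQ$ and clearing denominators, we get an equivariant homomorphism $\theta_0\colon\Ch^*(T)\to\Sigma$ which is injective modulo $\Sigma_0$. Put $\theta=|H|\theta_0$.

\emph{Construction of the surjection.} Let $V$ be a representation of $(T\times S_K)\rtimes H$, with $T$-weight spaces $V_{\chi}$. Through $\rho^{\dag}$, it defines an isocrystal on $X$, whose pull-back to $Y$ is the direct sum of the isocrystals defined by the $V_{\chi}$. Add $\theta(\chi)$ to the connection of the summand indexed by $\chi$. The result is overconvergent and $H$-equivariant, so it descends to an isocrystal $\sE_{\theta}(V)$ on $X$ with fiber $V$. This tensor functor defines a lift $\Pi(X)\to(T\times S_K)\rtimes H$ of $\rho^{\dag}$.

The image of $\Pi(Y)$ maps onto $S_K$ by Lemma \ref{lem:dense}. It also maps onto $T$, because a character $\chi$ of $T$ corresponds to the connection $d+\theta(\chi)$, which is trivial only if $\chi=0$. The derived group of this image is then $S_K$, and so the image is $T\times S_K$. Hence our homomorphism is surjective.

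\emph{The local structure.} Let $y\in\partial Y$ lie above $x\in\partial X$, and let $H_y\subset H$ be its stabilizer. View $\theta_0$ as an $H$-invariant element of $\Ch_*(T)\otimes\Sigma$. By (b), we can write $\theta_0=\alpha\,dt/t+\dlog h$ over $\sR_y$, where $h\in T(\sR_y)$ and $\alpha\in\Ch_*(T)\otimes\Zalg$ is the residue. The residue is $H_y$-invariant. Summing the translates of this equation under $H_y$ and multiplying by the index of $H_y$, we obtain
\[
\theta=\alpha\dlog s+\dlog h',\qquad s\in\sR_x^{\times},\quad h'\in T(\sR_y)^{H_y}.
\]
By \ref{para:unitroot}, the module $\sE_{\theta}(V)\otimes\sR_x$ is $(V\otimes\sR')^{I_x}$ with the connection $d+\theta$, where $I_x$ acts on $V$ through $\rho$. Since $T$ commutes with $S_K$, both $h'$ and $\alpha$ commute with the action of $I_x$. The gauge transformation by $h'$ removes the term $\dlog h'$. The eigenvalues $a$ of $\alpha$ on $V$ lie in $\Zalg$, and if $V_a$ denotes the eigenspace, we get
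\[
\sE_{\theta}(V)\otimes\sR_x\cong\bigoplus_a\sE_x(V_a)\otimes(\sR_x,\,d+a\dlog s).
\]
In view of \ref{para:kummer}, Theorem \ref{thm:index} now gives \eqref{eq:euler}.
\end{proof}

\section{Monodromy groups of overconvergent isocrystals.}

\subsection{The unipotent radical.}

The passage from a reductive group to an arbitrary one rests on the following standard argument (compare \cite{MS}).

\begin{lemma}\label{lem:unipotent}
Let $\Pi$ be an affine group scheme over $K$ such that $H^1(\Pi,-)$ preserves surjections of representations. Let $G$ be a linear algebraic group with unipotent radical $U$. Write $U^{\mathrm{ab}}=\bigoplus_jV_j^{n_j}$, where the $V_j$ are pairwise non-isomorphic irreducible representations of $G/U$. Then a surjection $\Pi\to G/U$ lifts to a surjection $\Pi\to G$ if and only if $n_j\leq\dim H^1(\Pi,V_j)$ for all $j$.
\end{lemma}

\begin{proof}
By the Levi decomposition, $G/[U,U]\cong U^{\mathrm{ab}}\rtimes G/U$. A lift to this group amounts to $n_j$ cocycles with values in $V_j$ for each $j$. The image of $\ker(\Pi\to G/U)$ is a subrepresentation of $U^{\mathrm{ab}}$. It is a proper one if and only if, for some $j$, a non-trivial linear combination of the $n_j$ cocycles is inflated from $G/U$. Since $H^1(G/U,V_j)=0$, the lift is surjective if and only if the $n_j$ classes are linearly independent for every $j$.

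It remains to lift a surjection $\Pi\to G/[U,U]$ to $G$. Any class in $H^2(\Pi,V)$ vanishes in $H^2(\Pi,V')$ for some representation $V'\supset V$, so it comes from $H^1(\Pi,V'/V)$. By the assumption on $\Pi$, it is zero. Hence we can lift successively along the lower central series of $U$. The resulting homomorphism is surjective, because a closed subgroup of $U$ which maps onto $U^{\mathrm{ab}}$ equals $U$.
\end{proof}

\begin{para}\label{para:free}
The lemma applies to $\Pi(X)$ by \ref{para:isoc}. It also applies to the proalgebraic completion $\Phi_b$ of the free group on $b$ generators. The algebraic quotients of $\Phi_b$ are the groups topologically generated by $b$ elements, and
\begin{equation}\label{eq:free}
\dim H^1(\Phi_b,V)=(b-1)\dim V+\dim V^{\Phi_b}.
\end{equation}
\end{para}

\subsection{Main Theorem.}

\begin{para}\label{para:pG}
Let $G$ be a linear algebraic group over $K$. We put $\Gamma=G/G^0$, $\Gamma'=\Gamma/p(\Gamma)$ and $\Ch=\Ch^*(G^0)$. Every linear algebraic group over $K$ has a finite subgroup meeting all its components \cite[Lemme 5.11]{BS}. Hence $p(G)$ maps onto $p(\Gamma)$. Moreover, $p(G)$ contains every torus of $G$, since the points of $p$-power order are dense in a torus. Thus $G/p(G)$ is an extension of $\Gamma'$, whose order is prime to $p$, by a unipotent group. Note also that $b=0$ means $X\cong\bA^1$, and that $b=1$ means $X\cong\Gm$.
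\end{para}

\begin{theorem}\label{thm:main}
The group $G$ is the monodromy group of an overconvergent isocrystal on $X$ if and only if the following two conditions hold.
\begin{itemize}
\item[\textup{(i)}] The group $G/p(G)$ is topologically generated by $b$ elements.
\item[\textup{(ii)}] If $b=0$, then $\Ch^{p(\Gamma)}=0$. If $b=1$, then $\Ch^{p(\Gamma)}=\Ch^{\Gamma}$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{The conditions are necessary.} Let $\Pi(X)\to G$ be a surjection. By Lemma \ref{lem:finite}, the quotient $\Gamma'$ comes from a Galois covering $X'\to X$, which is tame. In particular, $\Gamma'$ is generated by $b$ elements, and we fix a surjection $\Phi_b\to\Gamma'$. By Theorem \ref{thm:index} and \eqref{eq:free}, we have $\dim H^1(\Pi(X),V)=\dim H^1(\Phi_b,V)$ for every representation $V$ of $\Gamma'$. Applying Lemma \ref{lem:unipotent} to $G/p(G)$, first with $\Pi(X)$ and then with $\Phi_b$, we obtain (i).

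Assume that $b\leq1$. Then either $X'=X=\bA^1$, or $X'=\Gm$ with $\Gamma'$ acting through multiplication by roots of unity. In both cases $A_{X'}^{\dag}$ is a principal ideal domain. An isocrystal of rank one on $X'$ is thus given by a connection $d+a\,dt/t+dh$, with $h\in A_{X'}^{\dag}$ and $a\in K$, where $a=0$ if $b=0$. For large $n$, the series $\exp(p^nh)$ is a unit of $A_{X'}^{\dag}$. Therefore some positive power of this isocrystal is trivial if $b=0$, and has a $\Gamma'$-invariant isomorphism class if $b=1$.

The image $G_1$ of $\Pi(X')$ in $G$ is the inverse image of $p(\Gamma)$. Let $\chi\in\Ch^{p(\Gamma)}$. The obstruction to extending $\chi$ to $G_1$ lies in the torsion group $H^2(p(\Gamma),K^{\times})$, so a positive multiple of $\chi$ extends. The extension defines an isocrystal of rank one on $X'$. Hence a positive multiple of $\chi$ is zero if $b=0$, and is $\Gamma$-invariant if $b=1$. Since $\Ch$ is torsion-free, this proves (ii).

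\emph{The conditions are sufficient.} Assume (i) and (ii). Let $U$, $V_j$ and $n_j$ be as in Lemma \ref{lem:unipotent}, and put $R=G/U$. Let $T$ be the connected center of $R^0$, and let $S_K$ be the simply connected covering of the derived group of $R^0$. We have $\Ch\otimes\bQ=\Ch^*(T)\otimes\bQ$ as $\Gamma$-modules. Fix a pinning of $S_K$; it defines a split form $S$ over $\bQ$.

\emph{Step 1: the finite group.} The stabilizer of the pinning in $R$ maps onto $\Gamma$, and so does one of its finite subgroups. Take a minimal such finite subgroup $H_0$. By (i), the group $\Gamma'$ has $b$ generators. Their lifts to $H_0$ generate, together with $p(H_0)$, a subgroup which maps onto $\Gamma$. By minimality, this subgroup is $H_0$. Choose $n$ so that $T[p^n]$ acts non-trivially on every $V_j$ on which $T$ does, and put $H=T[p^n]\cdot H_0$.

Then $H/p(H)$ is generated by $b$ elements, $H$ acts on $T$ and on $S$ preserving the pinning, and multiplication gives a surjection
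\[
(T\times S_K)\rtimes H\longrightarrow R.
\]
By the choice of $n$, if both $S_K$ and $p(H)$ act trivially on $V_j$, then $V_j$ is a representation of $\Gamma'$.

\emph{Step 2: the reductive group.} Fix an integer $N$ larger than $|H|$ and than all the numbers $n_j+\dim V_j$. Choose $f\colon\pi_1(X)\to H$ by Lemma \ref{lem:swan}, and then its lift $\rho$ by Proposition \ref{prop:semisimple}.

Let $\tau$ be an irreducible constituent of $\Ch^*(T)\otimes K$. By Theorem \ref{thm:index},
\[
\dim H^1(\Pi(X),\tau)=(b-1)\dim\tau+\dim\tau^H+\Sw(\tau\circ f).
\]
This is positive if $p(H)$ acts non-trivially on $\tau$, because then $\Sw(\tau\circ f)\geq N>\dim\tau$. If $p(H)$ acts trivially, then by (ii) either $b\geq2$, or $b=1$ and $\tau$ is trivial; in both cases the dimension is again positive. Hence Proposition \ref{prop:torus} applies. It gives a surjection $\Pi(X)\to R$ for which every $V_j$ satisfies \eqref{eq:euler}.

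\emph{Step 3: the unipotent radical.} By Lemma \ref{lem:unipotent}, it remains to show that $n_j\leq\dim H^1(\Pi(X),V_j)$ for all $j$.

If $S_K$ acts non-trivially on $V_j$, then $\Sw(V_j\circ\rho)\geq N$ by the choice of $\rho$. If $S_K$ acts trivially and $p(H)$ does not, then $\Sw(V_j\circ\rho)=\Sw(V_j\circ f)\geq N$ by the choice of $f$. In both cases, \eqref{eq:euler} gives
\[
\dim H^1(\Pi(X),V_j)\geq N-\dim V_j\geq n_j.
\]

In the remaining case, $V_j$ is a representation of $\Gamma'$, and $V_j^{n_j}\rtimes\Gamma'$ is a quotient of $G$. It has no element of order $p$, so it is a quotient of $G/p(G)$, hence of $\Phi_b$ by (i). Lemma \ref{lem:unipotent}, \eqref{eq:free} and \eqref{eq:euler} then give
\[
n_j\leq(b-1)\dim V_j+\dim V_j^{\Gamma'}\leq\dim H^1(\Pi(X),V_j).
\]
This completes the proof.
\end{proof}

\subsection{Special cases.}

We end by spelling out the criterion in three situations. Recall that $L(G)$ is the subgroup generated by the tori of $G$.

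\begin{corollary}\label{cor:main}
Let $G$ be a linear algebraic group over $K$.
\begin{itemize}
\item[\textup{(i)}] Assume that $b\geq2$ and that the order of $G/G^0$ is prime to $p$. Then $G$ is a monodromy group on $X$ if and only if $G/L(G)$ is topologically generated by $b$ elements.
\item[\textup{(ii)}] Assume that $G$ is connected. Then $G$ is a monodromy group on $\bA^1$ if and only if $G=[G,G]$.
\item[\textup{(iii)}] The group $G$ is a monodromy group on every curve for which $b$ is large enough, in particular on some open subset of $\bA^1$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) We have $L(G)\subset p(G)$ by \ref{para:pG}. The group $G/L(G)$ is an extension of $G/G^0$ by a unipotent group, so it has no element of order $p$. Hence $L(G)=p(G)$, and Theorem \ref{thm:main} applies.

(ii) For a connected group and $b=0$, the two conditions of Theorem \ref{thm:main} say that $G$ has no non-trivial unipotent quotient and no non-trivial character. This is equivalent to $G=[G,G]$, because $G/[G,G]$ is the product of a torus and a vector group, and a non-trivial unipotent group is not perfect.

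(iii) In characteristic $0$, an extension of a finite group by a unipotent group is topologically generated by finitely many elements. This applies to $G/p(G)$.
\end{proof}

\end{document}
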